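\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\W}{\Omega}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Capa}{Cap}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Pointwise potential estimates for complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complex $m$-Hessian equation with density $f$ in domains of
$\C^n$, $2\le m<n$. We show that at every point the solution of the Dirichlet
problem lies between two Wolff potentials of $f$, formed with $L^q$ and $L^p$
averages on balls, for any $q<1<p$. Neither exponent can be taken equal to $1$.
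The main tool is a Harnack inequality with an arbitrarily small power loss.
We deduce criteria for boundedness and continuity of solutions, a geometric
description of the Hessian capacity, and a sharp bound on the dimension of the
set where an $m$-subharmonic function has a singularity of given order.
\end{abstract}

\maketitle

\noindent 2020 Mathematics Subject Classification: {\it 32W20, 32U05, 31C45, 35J60}.

\section{Introduction}

Since the work of S.~Ko\l odziej \cite{K} and U.~Cegrell \cite{Ce}, the size of
a solution of the complex Monge-Amp\`ere equation has been measured by comparing
the right-hand side with capacity. S.~Benelkourchi, V.~Guedj and A.~Zeriahi
\cite{BGZ} turned this into a full scale: each rate of domination by capacity
gives a rate of decay for the capacity of sublevel sets, hence a weighted energy
class containing the solution. Capacity methods also apply to complex Hessian
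equations \cite{DK}, \cite{Lu}. They tell how singular a solution may be. They
do not tell where it is singular, or how large it is at a given point.

For the $p$-Laplacian (T.~Kilpel\"ainen and J.~Mal\'y \cite{KM}) and for real
Hessian equations (D.~Labutin \cite{La}) much more is known: the solution is
controlled pointwise, from both sides, by the Wolff potential of the right-hand
side. This theory rests on Harnack's inequality, which fails in the complex
setting as soon as $m\ge2$. Indeed the functions $\max(\log|z_1|,-j)$ all solve
the homogeneous equation. Our aim is to show that the pointwise theory survives
nonetheless.

Fix $2\le m<n$. We write $B(x,r)$ for open balls, $B_r=B(0,r)$, and $|E|$ for
Lebesgue measure. We need the following notions.
\begin{itemize}
\item $\Gamma$ is the closed convex cone of Hermitian $n\times n$ matrices $A$
with $\sigma_1(A),\dots,\sigma_m(A)\ge0$, where $\sigma_k$ is the $k$-th
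elementary symmetric function of the eigenvalues.
\item A subharmonic function $u\not\equiv-\infty$ is $m$-subharmonic ($m$-sh)
if the matrices $\Hess u_r=((u_r)_{j\bar k})$ lie in $\Gamma$, where $u_r$ is
the standard regularization of $u$ at scale $r$. The Hessian measure $H_m(u)$
is $(dd^cu)^m\wedge(dd^c|z|^2)^{n-m}$, normalized so that it equals
$\sigma_m(\Hess u)\,dV$ for smooth $u$ (see \cite{Bl}).
\item $\W$ is a smooth bounded strictly $m$-pseudoconvex domain, i.e.\ it has a
defining function whose complex Hessian is interior to $\Gamma$ on
$\overline\W$. For $0\le f\in L^1(\W)$ there is a unique $\f$ in the Cegrell
class $\mathcal F_m(\W)$ with $H_m(\f)=f\,dV$ \cite{Lu}. We call it the
{\it potential} of $f$ in $\W$.
\item For $s>0$, extending $f$ by zero, we set
$$
M_sf(x,r)=\Big(\frac1{|B_r|}\int_{B(x,r)}f^s\,dV\Big)^{1/s},\qquad
W_s^Rf(x)=\int_0^R M_sf(x,r)^{1/m}\,r\,dr .
$$
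Up to a constant, $W_1^Rf(x)$ is the usual Wolff potential
$\int_0^R\big(r^{2m-2n}\mu(B(x,r))\big)^{1/m}\frac{dr}r$ of $\mu=f\,dV$.
\end{itemize}

Our main result is the following.

\vskip.2cm
\noindent{\bf Theorem A.} {\it Fix $0<q<1<p$. There are $c=c(n,m,q)>0$ and
$C=C(n,m,p)$ such that the potential $\f$ of any $0\le f\in L^1(\W)$ satisfies
$$
c\,W_q^{d(x)/9}f(x)\le-\f(x)\le C\,W_p^{2D}f(x)\qquad\text{for all }x\in\W,
$$
where $d(x)=\operatorname{dist}(x,\partial\W)$ and $D=\operatorname{diam}\W$.
The first inequality is false for $q=1$, and the second is false for $p=1$.}
\vskip.2cm

For $p>n/m$ the upper bound follows from the uniform estimate of S.~Dinew and
S.~Ko\l odziej \cite{DK}. For $q\le1/m$ the lower bound follows from
$\Delta\f\ge cf^{1/m}$. Theorem A shrinks the gap between $1/m$ and $n/m$ to the
single exponent $1$. It is proved in {\it section 4}. When $f$ satisfies a
reverse H\"older inequality, Labutin's estimate therefore holds with the usual
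Wolff potential, and one obtains a necessary and sufficient condition for the
solution to be locally bounded (Corollary \ref{weights}).

The substitute for Harnack's inequality is obtained in {\it section 3}, from a
convexity property of the regularizations $u_r$ proved in {\it section 2}.

\vskip.2cm
\noindent{\bf Theorem B.} {\it Let $u\le0$ be a continuous $m$-sh function in
$B_3$ with $H_m(u)=0$. Then for all $\e>0$ and $0<\delta\le1$,
$$
\sup_{B_1}|u|\le C(n,m,\e)\Big(\delta^{-\e}\int_{B_3}|u|\,dV
+\sup_{B_2}(u_\delta-u)\Big).
$$}
\vskip.1cm

The function $\max(\log|z_1|,\log\delta)-\log3$ shows that $\e=0$ is not allowed.

In {\it section 5} we return to capacities and sublevel sets. An $m$-sh function
may equal $-\infty$ on a complex hypersurface. Singularities of power type,
however, are confined to much smaller sets.

\vskip.2cm
\noindent{\bf Theorem C.} {\it Let $u$ be any $m$-sh function and $\alpha>0$.
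Let $S_\alpha(u)$ be the set of points $x$ such that
$\sup_{B(x,r)}u\le-r^{-\alpha}$ for arbitrarily small $r$. Then
$$
\dim_H S_\alpha(u)\le\max(2n-2m-m\alpha,\,0).
$$}
\vskip.1cm

Equality holds for $u=-|(z_1,\dots,z_k)|^{-\alpha}$ with $\alpha=2k/m-2$ and
$m<k\le n$.

The closest earlier result is the recent proof in \cite{OI} of Z.~B\l ocki's
conjecture \cite{Bl} that $m$-sh functions lie in $L^s_{loc}$ for $s<nm/(n-m)$.
The case of compact singularities was treated in \cite{DK}. The paper \cite{OI}
studies integrals of translates of $u$ as functions of the translation, and our
section 2 is in a related spirit. Theorem A gives another proof of that
integrability theorem, which we do not claim as new.

Let us also state the limits of this work. We treat absolutely continuous
measures and the Euclidean metric. For $m=n$ the upper bound in Theorem A
reduces to Ko\l odziej's estimate, and we prove nothing new in that case.

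\section{Regular approximants}

Fix a smooth function $\theta\ge0$ on $\R$, vanishing on $[1,\infty)$, with
$\int\theta(|z|^2)dV=1$, and set
$$
u_r(x)=\int\theta(|z|^2)\,u(x+rz)\,dV(z).
$$
If $u$ is $m$-sh, then $u_r$ is $m$-sh and $u_r\ge u$. Sums and maxima of $m$-sh
functions are $m$-sh. We shall use three known facts about continuous $m$-sh
functions (see \cite{Bl} and sections 1 and 2 of \cite{DK}).
\begin{itemize}
\item[(H1)] $H_m(u+v)\ge H_m(u)+H_m(v)$.
\item[(H2)] (Comparison principle.) Let $u,v$ be $m$-sh in a bounded open set
$U$ and continuous on $\overline U$, with $u\ge v$ on $\partial U$. Then
$\int_{\{u<v\}}H_m(v)\le\int_{\{u<v\}}H_m(u)$. If $H_m(v)\ge H_m(u)$, then
$v\le u$.
\item[(H3)] If $0\le f\in L^s(\W)$ with $s>n/m$, the potential $\f$ of $f$ is
continuous on $\overline\W$, vanishes on $\partial\W$, and satisfies
$\|\f\|_\infty\le C(\W,s)\|f\|_s^{1/m}$.
\end{itemize}
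For $f\in L^1(\W)$ the potentials of $\min(f,k)$ decrease, by (H2), and have
uniformly bounded masses. Their pointwise limit thus lies in $\mathcal F_m(\W)$
and is the potential of $f$.

When $u$ is plurisubharmonic, $u_r$ is convex in $\log r$. This fact underlies
the theory of Lelong numbers, and it is false for $m$-sh functions. We show that
the defect of convexity is compensated by the Hessian of another average of $u$.

We start with two algebraic lemmas. Put $\kappa=1/(n-m+1)$ and
$\one=(1,\dots,1)$, and identify vectors of $\R^n$ with diagonal matrices.

\begin{lem}\label{vector}
If $\lambda\in\Gamma$, then $\lambda-\lambda_ie_i+\kappa\lambda_i\one\in\Gamma$
for every $i$.
\end{lem}

\begin{proof}
For $\nu\in\R^n$ the polynomial $t\mapsto\sigma_m(\nu+t\one)$ has only real
roots, being a multiple of a derivative of $\prod(t+\nu_j)$. Its coefficients
are positive multiples of $1,\sigma_1(\nu),\dots,\sigma_m(\nu)$. Hence
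$\nu\in\Gamma$ if and only if it has no positive root.

By density we may assume that $\sigma_1(\lambda),\dots,\sigma_m(\lambda)>0$.
Set $\lambda'=\lambda-\lambda_ie_i$. It is classical that
$\sigma_j(\lambda')>0$ for $j\le m-1$. Let $Q(t)=\sigma_m(\lambda'+t\one)$. The
derivative $Q'(t)=\kappa^{-1}\sigma_{m-1}(\lambda'+t\one)$ has positive
coefficients, so its largest root $t_1$ is negative. By Rolle's theorem $Q$ is
convex on $[t_1,\infty)$, and this interval contains the largest root $t_*$ of
$Q$. Thus $0=Q(t_*)\ge Q(0)+t_*Q'(0)$, that is,
$$
t_*\le-\kappa\,\frac{\sigma_m(\lambda')}{\sigma_{m-1}(\lambda')}<\kappa\lambda_i .
$$
The last inequality holds because
$\sigma_m(\lambda')+\lambda_i\sigma_{m-1}(\lambda')=\sigma_m(\lambda)>0$.
So $t\mapsto Q(\kappa\lambda_i+t)$ has no positive root.
\end{proof}

For a Hermitian matrix $A$ and a column vector $w\in\C^n$, set
$$
L_w(A)=\kappa\,(w^*Aw)\,I-\tfrac12\,(A\,ww^*+ww^*A).
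$$

\begin{lem}\label{matrix}
For every $\eta>0$ there is $N\ge1$ such that for all $A\in\Gamma$ and
$w\in\C^n$,
$$
L_w(A)+N|w|^2A+\eta|w|^2(\tr A)\,I\in\Gamma .
$$
\end{lem}

\begin{proof}
Let $\Gamma^*=\{S\,:\,\tr(SA)\ge0\text{ for all }A\in\Gamma\}$ be the dual cone.
Its elements are nonnegative matrices, since $\Gamma$ contains all nonnegative
matrices. We claim that
\begin{equation}\label{null}
A\in\Gamma,\quad S\in\Gamma^*,\quad\tr(SA)=0
\quad\Longrightarrow\quad\tr(SL_w(A))\ge0 .
\end{equation}
Indeed, for $X$ skew-Hermitian the function $t\mapsto\tr(Se^{tX}Ae^{-tX})$ is
nonnegative and vanishes at $0$. Hence $\tr(X[A,S])=0$ for all such $X$, and $A$
and $S$ commute. In a suitable unitary basis they are diagonal, with entries
$\lambda_i$ and $s_i$, and
$$
\tr(SL_w(A))=\sum_i|w_i|^2\,\lambda_i\,(\kappa\tr S-s_i).
$$
Since $\sum s_j\lambda_j=0$, the number $\lambda_i(\kappa\tr S-s_i)$ is the
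pairing of $S$ with the vector of Lemma \ref{vector}. It is thus nonnegative,
which proves \eqref{null}.

On $\Gamma$ we have $\tr A^2=(\tr A)^2-2\sigma_2(A)\le(\tr A)^2$. So the triples
$(A,S,w)\in\Gamma\times\Gamma^*\times\C^n$ with $\tr A=\tr S=|w|=1$ form a
compact set. On its compact subset where $\tr(SL_w(A))\le-\eta$, the function
$\tr(SA)$ is positive by \eqref{null}, hence bounded away from zero. Therefore,
for $N$ large,
$$
\tr(SL_w(A))+N\tr(SA)+\eta\ge0
$$
for all normalized triples. We conclude by homogeneity, since
$\Gamma=\Gamma^{**}$.
\end{proof}

Write $\mathcal D=r\,\partial/\partial r$.

\begin{pro}\label{convex}
For every $0<\e<1$ there is a smooth function $k\ge0$ on $[0,\infty)$, vanishing
on $[1,\infty)$, with the following property. If $u$ is $m$-sh and
$\tilde u_r(x)=\int k(|z|^2)u(x+rz)\,dV(z)$, then
\begin{equation}\label{ode}
r^2\Hess\tilde u_r+\big(\mathcal D^2u_r+\e\,\mathcal Du_r\big)\,I\in\Gamma
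\end{equation}
at every point $x$ such that $u$ is defined near $\overline B(x,r)$.
\end{pro}

\begin{proof}
All terms are convolutions of $u$ with smooth kernels, so we may assume that $u$
is smooth. Write $s=|z|^2$ and $A=(u_{j\bar l})(x+rz)$. All integrals below are
taken in $z\in\C^n$. Set
$$
\Theta(s)=\int_s^\infty\theta,\qquad g=(n-1)\Theta-s\theta,
\qquad\text{so that}\quad g'=-(n\theta+s\theta').
$$
Since $\theta z_j=-\partial\Theta(|z|^2)/\partial\bar z_j$, an integration by
parts gives
$$
\mathcal Du_r=2r\operatorname{Re}\int\theta\sum_jz_ju_j(x+rz)
=2r^2\int\Theta\tr A .
$$
The right-hand side equals $2r^{2-2n}\int\Theta(|y|^2/r^2)\tr\Hess u(x+y)\,dV(y)$.
Differentiating it in $r$ we get
\begin{equation}\label{id1}
\mathcal D^2u_r=-4r^2\int g\tr A,\qquad\text{hence}\qquad
r^2\int s\theta\tr A=\frac{n-1}2\,\mathcal Du_r+\frac14\,\mathcal D^2u_r .
\end{equation}

Take $w=\bar z$. The $(j,l)$ entry of $ww^*A$ is $\bar z_j\sum_iz_iu_{i\bar l}$.
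Two integrations by parts yield
\begin{align*}
\int\theta\,\bar z_j\sum_iz_i\,u_{i\bar l}(x+rz)
&=-\frac1r\int(n\theta+s\theta')\,\bar z_j\,u_{\bar l}(x+rz)\\
&=\frac1r\int\frac{\partial g(|z|^2)}{\partial z_j}\,u_{\bar l}(x+rz)
=-\int g\,u_{j\bar l}(x+rz).
\end{align*}
Thus $\int\theta\,ww^*A=-\int gA$. Taking the adjoint and the trace of this
identity, we obtain
\begin{equation}\label{id2}
\int\theta\,L_w(A)=\int gA-\kappa\Big(\int g\tr A\Big)I .
\end{equation}

Now multiply the matrix of Lemma \ref{matrix} by $r^2\theta(|z|^2)$ and
integrate. The result lies in $\Gamma$. By \eqref{id1} and \eqref{id2} it equals
$$
r^2\int(g+Ns\theta)A+\Big(\frac{\kappa+\eta}4\,\mathcal D^2u_r
+\frac{\eta(n-1)}2\,\mathcal Du_r\Big)I .
$$
Choose $\eta$ so that $2\eta(n-1)/(\kappa+\eta)=\e$. Then \eqref{ode} holds with
$$
k=\frac4{\kappa+\eta}\big((n-1)\Theta+(N-1)s\theta\big)\ge0. \qedhere
$$
\end{proof}

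Integrating \eqref{ode} in $r$ produces a small function which is strictly
$m$-sh wherever $u_\delta$ is very negative.

\begin{cor}\label{barrier}
Let $u$ be $m$-sh near $\overline B_2$, with $-\Lambda\le u\le0$ on
$\overline B_2$. Set $a=\int_{B_2}|u|\,dV$ and fix $\e,\delta\in(0,1)$. There is
a smooth function $V$ on $\overline B_1$ such that
$$
-C\delta^{-\e}a^{1/2n}\le V\le0,\qquad
\Hess V+(u_\delta+C\delta^{-\e}a)\,I\in\Gamma ,
$$
where $C=C(n,m,\e,\Lambda)$.
\end{cor}

\begin{proof}
Let $G(r)=((r/\delta)^\e-1)/\e$. Then $G(\delta)=0$,
$0\le G\le\delta^{-\e}/\e$ on $[\delta,1]$, and $\mathcal DG-\e G=1$. Set
$$
V=\int_\delta^1G(r)\,\tilde u_r\,r\,dr\le0 .
$$
We multiply \eqref{ode} by $G(r)/r$ and integrate by parts over $[\delta,1]$.
This gives
$$
\Hess V+\big(G(1)\,\mathcal Du_r|_{r=1}-u_1+u_\delta\big)I\in\Gamma .
$$
Both $u_1$ and $\mathcal Du_r|_{r=1}$ are bounded by $Ca$ on $\overline B_1$,
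whence the second assertion. The first one follows from
$$
|\tilde u_r|\le C\min(\Lambda,ar^{-2n})\le C\Lambda^{1-1/2n}a^{1/2n}r^{-1}.
\qedhere
$$
\end{proof}

\section{The homogeneous equation}

We first prove Theorem B at a point where $|u|$ is comparable to its local
maximum.

\begin{lem}\label{normal}
Let $u$ be continuous and $m$-sh near $\overline B_2$, with $H_m(u)=0$. Let
$\e,\delta\in(0,1)$ and assume that
$$
-\Lambda\le u\le0\ \text{ on }\overline B_2,\qquad u(0)=-1,\qquad
u_\delta-u\le\tfrac14\ \text{ on }B_1 .
$$
Then $a:=\int_{B_2}|u|\,dV\ge c\,\delta^\e$, where $c=c(n,m,\e,\Lambda)>0$.
\end{lem}

\begin{proof}
We may assume $a\le1$. Set $\tau=(\delta^{-\e}a)^{1/2n}$. Corollary
\ref{barrier}, applied with the exponent $\e/2n$, gives $V$ with
$$
-C_1\tau\le V\le0,\qquad\Hess V+(u_\delta+C_1\tau)I\in\Gamma .
$$
It suffices to show that $48\Lambda C_1\tau>1$. Assume the contrary, and set
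$$
\psi=12\Lambda V-2\Lambda|z|^2\le0 .
$$
Then $(u-\psi)(0)\le-3/4$, while $u-\psi\ge\Lambda>0$ on $\partial B_1$. So
$u-\psi$ attains its minimum $b\le-3/4$ over $\overline B_1$ at an interior
point $y$.

We have $u(y)\le b$, hence $u_\delta(y)\le-1/2$. As $C_1\tau\le1/4$, it follows
that $\Hess V(y)-\frac14I\in\Gamma$, and so $\Hess\psi(y)-\Lambda I\in\Gamma$.
The function $\tilde\psi=\psi-\frac\Lambda2|z-y|^2$ is therefore $m$-sh on a
small ball $B(y,t)\Subset B_1$. On the boundary of this ball,
$$
\tilde\psi+b+\Lambda t^2/2\le u .
$$
Since $H_m(u)=0$, this inequality holds inside the ball by (H2). At $y$ it reads
$\Lambda t^2/2\le0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume $\e<1$ and $u\not\equiv0$. Set $a=\int_{B_3}|u|\,dV$ and
$\omega=\sup_{B_2}(u_\delta-u)$. Let $x\in B_2$ be a point where
$(2-|z|)^{2n}|u(z)|$ attains its maximum $K$ over $\overline B_2$. Since
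$\sup_{B_1}|u|\le K$, it suffices to bound $K$.

Put $T=|u(x)|$ and $r=(2-|x|)/4\le1/2$. Then $K=(4r)^{2n}T$, and $|u|\le4^nT$ on
$\overline B(x,2r)$. There are three cases.

If $T\le4\omega$, then $K\le C\omega$.

If $T>4\omega$ and $\delta\ge r$, then
$\frac34T\le|u_\delta(x)|\le C\delta^{-2n}a\le Cr^{-2n}a$, so $K\le Ca$.

If $T>4\omega$ and $\delta<r$, Lemma \ref{normal} applies to $u(x+rz)/T$, with
$\Lambda=4^n$ and with $\delta/r$ in place of $\delta$. It gives
$r^{-2n}a/T\ge c\,\delta^\e$, so $K\le C\delta^{-\e}a$.
\end{proof}

\section{The range of the complex Hessian operator}

For a Borel set $E\subset B_1$ with $|E|>0$, let $\f_E$ denote the potential of
$\one_E$ in the ball $B_9$. We shall see that away from $E$ it has size
$|E|^{1/m}$, up to arbitrarily small powers of $|E|$. Theorem A will follow by
superposition.

To apply Theorem B we need a modulus of continuity which does not depend on $E$.
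Estimates of this kind are known (see \cite{GKZ}, \cite{N}). We include a short
proof along the same lines.

\begin{lem}\label{holder}
Let $\gamma=1/(mn)$ and $\f=\f_E$. For $0<\delta\le1$ we have
$\f_\delta-\f\le C(n,m)\,\delta^\gamma$ on $B_{9-\delta}$.
\end{lem}

\begin{proof}
By (H2), $|z|^2-81\le\f\le0$. Hence $\f_\delta-\f\le18\delta$ on
$\partial B_{9-\delta}$. By Fubini's theorem
$\int_{B_{9-\delta}}\f_\delta\le\int_{B_{9-2\delta}}\f$, so
$$
\int_{B_{9-\delta}}(\f_\delta-\f)\,dV\le
\int_{B_{9-\delta}\setminus B_{9-2\delta}}|\f|\,dV\le C\delta^2 .
$$
The open set $U=\{z\in B_{9-\delta}:\f_\delta-\f>18\delta\}$ thus has volume at
most $C\delta$. By (H3) with $s=n$, the potential $v$ of $\one_U$ in $B_9$
satisfies $|v|\le C\delta^\gamma$.

Now $\f_\delta+v-18\delta\le\f$ on $\partial U$, and
$H_m(\f_\delta+v)\ge dV\ge H_m(\f)$ in $U$. By (H2),
$\f_\delta-\f\le18\delta+|v|$ in $U$.
\end{proof}

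\begin{pro}\label{sets}
For every $\e>0$ there are $c,C>0$, depending only on $n,m,\e$, such that
$$
\max_{\partial B_4}|\f_E|\le C\,|E|^{(1-\e)/m},\qquad
\min_{\overline B_1}|\f_E|\ge c\,|E|^{(1+\e)/m}.
$$
\end{pro}

\begin{proof}
Set $\f=\f_E$, $\Lambda=\max_{\partial B_4}|\f|>0$, $a=\int_{B_7}|\f|\,dV$ and
$\rho=|z|^2/81-1$. We first check that
\begin{equation}\label{mass}
a\le C|E|^{1/m}\qquad\text{and}\qquad|E|^{1/m}\le C\Lambda .
\end{equation}
Since $\{\f<-t\}\subset\{\f<t\rho\}$, (H2) gives $|\{\f<-t\}|\le Ct^{-m}|E|$ for
all $t>0$. As $m\ge2$, this proves the first inequality.

For the second one, note that $2\Lambda\rho\le\f$ on the boundary of the shell
$\{4<|z|<9\}$. Since $H_m(\f)=0$ in the shell, the inequality holds there too.
So $\psi=\max(\f,2\Lambda\rho)$ coincides with $\f$ in the shell, and
$\int H_m(\psi)=|E|$ by Stokes' theorem. As $3\Lambda\rho<\psi$ in $B_9$, (H2)
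yields $|E|\le\int H_m(3\Lambda\rho)=C\Lambda^m$.

For $|x|=4$ the ball $B(x,3)$ lies in $B_7\setminus\overline B_1$, where
$H_m(\f)=0$. Theorem B, with exponent $\gamma\e$, and Lemma \ref{holder} give
\begin{equation}\label{key}
\Lambda\le C_2\,(\delta^{-\gamma\e}a+\delta^\gamma)\qquad
\text{for all }0<\delta\le1 .
\end{equation}
Choose $\delta$ with $\delta^\gamma=c_0|E|^{1/m}$. Here $c_0>0$ is independent
of $E$ and so small that $\delta\le1$ and $C_2\delta^\gamma\le\Lambda/2$, which
is possible by \eqref{mass}. Then \eqref{key} becomes
$$
\Lambda\le C\,|E|^{-\e/m}a .
$$
Combined with \eqref{mass}, this gives both $\Lambda\le C|E|^{(1-\e)/m}$ and
$a\ge c|E|^{(1+\e)/m}$. Finally, for $x\in\overline B_1$ we have
$B_7\subset B(x,8)\subset B_9$, so $|\f(x)|\ge a/|B_8|$ by the sub-mean value
inequality.
\end{proof}

\begin{pro}\label{sub}
Let $p>1$, and let $f\ge0$ be bounded and vanish outside $B(y,r)$. There is a
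continuous $m$-sh function $v\le0$ on $\C^n$ such that $H_m(v)\ge f\,dV$ and
$$
|v(z)|\le C(n,m,p)\,r^2M_pf(y,r)^{1/m}\qquad\text{for }|z-y|\ge4r .
$$
\end{pro}

\begin{proof}
By translation, dilation and homogeneity we may assume that $B(y,r)=B_1$ and
$\|f\|_p=1$. Fix $\e>0$ with $p(1-\e)>1$.

We first extend the functions $\f_E$ to $\C^n$. Recall that
$K(z)=-|z|^{2-2n/m}$ is $m$-sh. Let $K_4<K_9<0$ be its values on $\partial B_4$
and $\partial B_9$. Set $\Lambda=\max_{\partial B_4}|\f_E|$,
$b=3\Lambda/(K_9-K_4)$ and $\psi=\f_E+bK_9-\Lambda$. Then $\psi>bK$ on
$\partial B_4$ and $\psi<bK$ on $\partial B_9$. Define
$$
v_E=\psi\ \text{ on }B_4,\qquad
v_E=\max(\psi,bK)\ \text{ on }B_9\setminus B_4,\qquad
v_E=bK\ \text{ elsewhere}.
$$
This is a continuous negative $m$-sh function with $H_m(v_E)\ge\one_E\,dV$. By
Proposition \ref{sets}, $|v_E|\le C|E|^{(1-\e)/m}$ outside $B_4$.

Now let $E_0=B_1$ and $E_k=\{f>2^{k-1}\}$ for $k\ge1$. Then
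$f\le\sum2^k\one_{E_k}$ and $|E_k|\le C2^{-kp}$. Set $v=\sum2^{k/m}v_{E_k}$,
summing over the finitely many $k$ with $|E_k|>0$. Then $H_m(v)\ge f\,dV$ by
(H1), and outside $B_4$,
$$
|v|\le C\sum_{k\ge0}2^{k(1-p(1-\e))/m}\le C. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem A]
By monotone convergence it suffices to treat bounded $f$. Then $\f$ is
continuous on $\overline\W$. We may assume $x=0$.

\vskip.1cm
\noindent{\it The upper bound.} Let $r_j=2^{-j}D$ and
$A_j=\{r_{j+1}\le|z|<r_j\}$. Cover $A_j$ by at most $C(n)$ balls of radius
$r_j/8$ centred in $A_j$. The centres are at distance at least $4\cdot r_j/8$
from the origin. Apply Proposition \ref{sub} to the restriction of $f\one_{A_j}$
to each of these balls, and add the resulting functions. We get a continuous
$m$-sh function $v_j\le0$ on $\C^n$ with
$$
H_m(v_j)\ge f\one_{A_j}dV,\qquad|v_j(0)|\le Cr_j^2\,M_pf(0,r_j)^{1/m}.
$$
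Set also $w_J(z)=\|f\|_\infty^{1/m}r_J^2\,v_{B_1}(z/r_J)$, with $v_{B_1}$ as in
the previous proof. Then $H_m(w_J)\ge f\one_{B_{r_J}}dV$, and $w_J(0)\to0$ as
$J\to\infty$.

Since $\W\subset B_D$, (H1) and (H2) give $\f\ge w_J+\sum_{j<J}v_j$ in $\W$.
Letting $J\to\infty$ we obtain
$$
-\f(0)\le C\sum_{j\ge0}r_j^2\,M_pf(0,r_j)^{1/m}\le C\,W_p^{2D}f(0),
$$
because $M_pf(0,r_j)\le CM_pf(0,r)$ for $r_j\le r\le2r_j$.

\vskip.1cm
\noindent{\it The lower bound.} Let $d=d(0)$ and $h(r)=\max_{\overline B_r}\f$.
We claim that
\begin{equation}\label{osc}
r^2M_qf(0,r)^{1/m}\le C\,\big(h(9r)-h(r)\big)\qquad\text{for }0<9r\le d .
\end{equation}
After a dilation we may assume $r=1$. Put $\omega=h(9)-h(1)$ and fix $\e>0$ with
$q(1+\e)<1$. Let $t>0$ be such that $E=B_1\cap\{f>t\}$ has positive volume. By
(H2), $\f-h(9)\le t^{1/m}\f_E$ in $B_9$. Taking the maximum over $\overline B_1$
and using Proposition \ref{sets}, we get
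$\omega\ge c\,t^{1/m}|E|^{(1+\e)/m}$. Thus for all $t>0$,
$$
|B_1\cap\{f>t\}|\le C\min\big(1,(\omega^m/t)^{1/(1+\e)}\big).
$$
Integrating against $qt^{q-1}dt$ gives $\int_{B_1}f^q\,dV\le C\omega^{mq}$,
which is \eqref{osc}.

Since $\f(0)\le h\le0$, we have for $0<s<d/9$
$$
\int_s^{d/9}\big(h(9r)-h(r)\big)\frac{dr}r
=\int_{d/9}^dh(r)\,\frac{dr}r-\int_s^{9s}h(r)\,\frac{dr}r\le-\f(0)\log9 .
$$
The lower bound follows from \eqref{osc} by letting $s\to0$.

\vskip.1cm
\noindent{\it The exponent $p=1$.} Take $\W=B_2$ and
$f=\delta^{-2}\one_{B_1\cap\{|z_1|<\delta\}}$. Then $M_1f(x,r)\le Cr^{-2}$ for
all $x$ and $r$. As $m\ge2$, the potential $W_1^8f$ is bounded independently of
$x$ and $\delta$. On the other hand, the Chern--Levine--Nirenberg inequality
gives
$$
c\log(1/\delta)\le\int_{B_1}\big|\log|z_1|\big|\,H_m(\f)\le C\|\f\|_\infty^m .
$$
So $\|\f\|_\infty\to\infty$ as $\delta\to0$.

\vskip.1cm
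\noindent{\it The exponent $q=1$.} Take $\W=B_2$ and write $z=(z_1,z')$. For $t$
large, set
$$
g=t(|z'|^2-5),\qquad v=\log(|z_1|^2+e^g),\qquad f=\sigma_m(\Hess v).
$$
The function $v$ is smooth, plurisubharmonic, and at most $\log5$ on $\W$. Hence
$\f\ge v-\log5$ by (H2). At $x=(1/20,0)$ this gives $-\f(x)\le\log2000$.

Let $w=e^g/(|z_1|^2+e^g)$. Where $z_1\ne0$,
$$
\Hess v=wt\operatorname{diag}(0,1,\dots,1)+w(1-w)\,\xi\xi^*
$$
for a vector $\xi$ with $\xi_1=1/z_1$. Keeping only the first principal minor of
order $m$, we find $f\ge(wt)^{m-1}w(1-w)|z_1|^{-2}$. Integrating over
$\{|z'|\le1/20,\ e^g\le|z_1|^2\le2e^g\}$ gives
$\int_{B(x,1/10)}f\,dV\ge ct^{m-1}$. Since $d(x)/9>1/5$, we conclude that
$W_1^{d(x)/9}f(x)\to\infty$ as $t\to\infty$.
\end{proof}

For a large class of densities the two bounds of Theorem A match.

\begin{cor}\label{weights}
Let $0\le f\in L^1_{loc}(\C^n)$ satisfy a reverse H\"older inequality
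$M_pf(x,r)\le K\,M_1f(x,r)$ on all balls, for some $p>1$. Let $\f$ be the
potential of $f|_\W$. Then
$$
c\,W_1^{d(x)/9}f(x)\le-\f(x)\le C\,W_1^{2D}f(x)\qquad\text{for all }x\in\W,
$$
with constants depending only on $n,m,p,K$. In particular:
\begin{itemize}
\item $\f(x)=-\infty$ if and only if $W_1^1f(x)=+\infty$;
\item $\f$ is locally bounded in $\W$ if and only if $W_1^1f$ is;
\item for $s>0$, the weighted energy density $|\f|^sf$ is locally integrable in
$\W$ if and only if $(W_1^1f)^sf$ is.
\end{itemize}
\end{cor}

\begin{proof}
By H\"older's inequality $M_1f\le(M_{1/2}f)^\tau(M_pf)^{1-\tau}$ for some
$\tau\in(0,1)$. The hypothesis then gives $M_1f\le CM_{1/2}f$, and we apply
Theorem A with $q=1/2$. On a compact subset of $\W$ the potentials
$W_1^{d(x)/9}f$, $W_1^1f$ and $W_1^{2D}f$ differ by bounded functions.
\end{proof}

\begin{cor}\label{kato}
Assume that $\sup_\W W_p^Rf\to0$ as $R\to0$, for some $p>1$. Then the potential
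of $f$ is continuous on $\overline\W$ and vanishes on $\partial\W$. This is the
case if $M_pf(x,r)\le Cr^{-\lambda}$ for some $p>1$ and $\lambda<2m$.
\end{cor}

\begin{proof}
The hypothesis implies $f\in L^p(\W)$. Let $\f_k$ be the potential of
$\min(f,k)$, and set $g_k=(f-k)_+$. For $l>k$, (H1), (H2) and Theorem A give
$$
0\le\f_k-\f_l\le C\sup_\W W_p^{2D}g_k\le C\sup_\W W_p^Rf+C_R\|g_k\|_p^{1/m}.
$$
Letting $k\to\infty$ and then $R\to0$ shows that $(\f_k)$ converges uniformly.
\end{proof}

The condition $f\in L^s$, $s>n/m$, of \cite{DK} is the special case $p=s$,
$\lambda=2n/s$. Here $p$ may be arbitrarily close to $1$. The density
$|z|^{-2m}$ shows that $\lambda=2m$ is not allowed.

\section{Capacity estimates}

Used together, the two halves of Theorem A control the sublevel sets of an
arbitrary $m$-sh function, with no assumption on its Hessian mass.

\begin{pro}\label{level}
Let $u\le0$ be $m$-sh near $\overline B_{20}$, and let $0<q<1<p$ and $t>0$. If
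$f\ge0$ is bounded and vanishes outside a compact set
$F\subset B_1\cap\{u<-t\}$, then
$$
t\,\|f\|_q^{1/m}\le C(n,m,p,q)\,\Big|\sup_{B_1}u\Big|\,\sup_{B_{20}}W_p^{80}f .
$$
\end{pro}

\begin{proof}
We may assume $\|f\|_q>0$. Let $\f$ be the potential of $f$ in $B_{20}$. For
small $r$ we have $u_r\le t\f/\|\f\|_\infty$ on $F\cup\partial B_{20}$. Since
$H_m(\f)=0$ outside $F$, (H2) yields $u\le u_r\le t\f/\|\f\|_\infty$ in
$B_{20}$.

By Theorem A, $\|\f\|_\infty\le C\sup W_p^{80}f$. For $x\in B_1$ we have
$d(x)/9\ge19/9>2$, so Theorem A also gives $-\f(x)\ge c\|f\|_q^{1/m}$.
\end{proof}

If $f=\one_F$ and $p<n/m$, then $W_p^{80}f\le C|F|^{1/n}$. Letting $q$ approach
$1$, we find $|B_1\cap\{u<-t\}|=O(t^{-s})$ for every $s<nm/(n-m)$. This is the
integrability theorem of \cite{OI}.

Other choices of $f$ give finer information. Let
$$
\mathcal H^d_\infty(K)=\inf\Big\{\sum r_i^d\,:\,K\subset\bigcup B(x_i,r_i)\Big\}
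$$
be the Hausdorff content. We call {\it $\delta$-set} a union of closed dyadic
cubes of side $\delta$ contained in $B_1$.

\begin{lem}\label{frostman}
Let $K$ be a $\delta$-set, $p>1$, $0<d\le2n-2m$, and
$\vartheta=(2n-2m-d)/m$. There is a function $f\ge0$, vanishing outside $K$,
such that
$$
\int f\,dV\ge c\,\mathcal H^d_\infty(K),\qquad f\le C\delta^{-2n},\qquad
W_p^{80}f\le C\delta^{-\vartheta-2n(p-1)},
$$
where $c,C>0$ do not depend on $K$ or $\delta$.
\end{lem}

\begin{proof}
By Frostman's lemma \cite[Theorem 8.8]{M} there is a measure $\nu$ on $K$ with
$\nu(B(x,r))\le r^d$ for all balls and $\nu(K)\ge c\mathcal H^d_\infty(K)$.
Assign each point of $K$ to one of the cubes of $K$ containing it, and spread
the corresponding mass uniformly over that cube. The resulting density satisfies
$f\le C\delta^{d-2n}$, and $M_1f(x,r)\le Cr^{d-2n}$ for $r\ge\delta$.

The radii $r\le\delta$ contribute at most $C\delta^{-\vartheta}$ to $W_p^{80}f$.
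For $r\ge\delta$ we use $(M_pf)^p\le\|f\|_\infty^{p-1}M_1f$ to get
$$
r^2M_pf(x,r)^{1/m}\le Cr^{-\vartheta}(r/\delta)^{(2n-d)(p-1)/(pm)}
\le C\delta^{-\vartheta}(r/\delta)^{2n(p-1)} .
$$
It remains to integrate against $dr/r$ over $[\delta,80]$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The statement is local. Rescaling a small ball to $B_{21}$ and subtracting a
positive constant from $u$ can only enlarge $S_\alpha(u)$. We may thus assume
that $u\le0$ near $\overline B_{20}$, and consider only
$S=S_\alpha(u)\cap B_{1/2}$. Fix $d$ with
$$
\max(2n-2m-m\alpha,\,0)<d\le2n-2m,
$$
so that $\vartheta<\alpha$ in Lemma \ref{frostman}.

For $\delta=2^{-j}$ set $t=(3\sqrt{2n}\,\delta)^{-\alpha}$. Let $K_j$ be the
union of the closed dyadic cubes of side $\delta$ contained in
$B_1\cap\{u<-t\}$. If $x\in B_{1/2}$, $r$ is small and
$\sup_{B(x,r)}u\le-r^{-\alpha}$, then $x\in K_j$ for the index $j$ such that
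$\sqrt{2n}\,\delta<r\le2\sqrt{2n}\,\delta$. So every point of $S$ lies in
infinitely many $K_j$.

Let $f$ be given by Lemma \ref{frostman} for $K_j$. Then
$$
\int f^q\,dV\ge\|f\|_\infty^{q-1}\int f\,dV
\ge c\,\delta^{2n(1-q)}\mathcal H^d_\infty(K_j),
$$
and Proposition \ref{level} yields
$$
\mathcal H^d_\infty(K_j)^{1/(qm)}\le
C\,\delta^{\,\alpha-\vartheta-2n(p-1)-2n(1-q)/(qm)} .
$$
The exponent is positive when $p$ and $q$ are close to $1$. Hence
$\sum_j\mathcal H^d_\infty(K_j)<\infty$. Therefore $\mathcal H^d_\infty(S)=0$,
and $\dim_HS\le d$.
\end{proof}

We close with a geometric description of the capacity
$$
\Capa_m(K)=\sup\Big\{\int_KH_m(v)\,:\,v\text{ is $m$-sh in }B_{20},\
-1\le v\le0\Big\},
$$
which is the Hessian counterpart of the capacity used in \cite{BGZ}.

\begin{cor}
For every $\e>0$ there are $c,C>0$ such that every $\delta$-set $K$ satisfies
$$
c\,\delta^\e\,\mathcal H^{2n-2m}_\infty(K)\le\Capa_m(K)
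\le C\,\mathcal H^{2n-2m}_\infty(K).
$$
\end{cor}

\begin{proof}
The rescaled Chern--Levine--Nirenberg inequality gives
$\Capa_m(B_1\cap B(x,r))\le Cr^{2n-2m}$, and the upper bound follows by
subadditivity.

For the lower bound, take $f$ from Lemma \ref{frostman} with $d=2n-2m$ and
$2nm(p-1)=\e$. By Theorem A its potential $\f$ in $B_{20}$ satisfies
$\|\f\|_\infty^m\le C\delta^{-\e}$. Testing the capacity with
$v=\f/\|\f\|_\infty$ gives $\Capa_m(K)\ge c\,\delta^\e\int f\,dV$.
\end{proof}

The factor $\delta^\e$ cannot be removed, since a piece of complex hyperplane
has positive content and zero capacity.

\end{document}
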